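\documentclass{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Top}{\mathsf{T}}
\newcommand{\bTop}{\overline{\mathsf{T}}}
\newcommand{\Kh}{\mathrm{Kh}}

\title{On mutant knots with different Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Integral Khovanov homology is shown not to be invariant under Conway
mutation of knots. For every odd prime $p$ we construct mutant knots whose
homology groups, in one bidegree, have different $p$-torsion. The
construction uses oriented states with cusps to compute the top homology of
a family of tangles, and produces a tangle whose top homology admits no
grading by the parity of the number of dots. As an application, the Lee
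spectral sequence of a knot can have arbitrarily long differentials.
\end{abstract}

\section{Introduction}

The goal of this paper is to show that Khovanov homology \cite{Kh} can tell
mutant knots apart. A {\it mutant} of a knot is obtained by cutting out a
tangle with four ends, rotating it through $\pi$ and gluing it back. For
each odd prime $p$ we find mutant knots $K$ and $K'$, a bidegree $(i,j)$ and
a finitely generated $\Z[\frac12]$-module $U$ such that
\[
\Kh^{i,j}(K;\Z[\tfrac12])\cong U\oplus \Z/p^2\oplus(\Z/p)^2,\qquad
\Kh^{i,j}(K';\Z[\tfrac12])\cong U\oplus (\Z/p)^3 .
\]
\bigbreak

Mutation preserves the Jones polynomial. Wehrli \cite{We1} found mutant
{\it links} with different Khovanov homology. His mutation moves a knotted
arc from one component to another, so it has no analogue for knots.
Bar-Natan \cite{BN3} outlined an argument for invariance in the case of
knots, and invariance was later proved with $\Z/2$ coefficients by Wehrli
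\cite{We2} and Bloom \cite{Bl}. Bloom also proved it for odd Khovanov
homology. Kotelskiy, Watson and Zibrowius \cite{KWZ} described the effect of
mutation on the complex of a tangle as a change of signs, and showed that
the Rasmussen invariant over any field is preserved; see also their recent
preprint \cite{KWZ2}. The more general genus two mutation can change
Khovanov homology \cite{DGST}. For Conway mutation of knots, with integer
coefficients, the question has to our knowledge remained open. The two
groups displayed above have the same dimension after tensoring with any
field, so the difference between them is an integral one.
\bigbreak

Our construction has parallels with the categorification of the arrow polynomial by
Dye, Kauffman and Manturov \cite{DKM}. They work with oriented states, in
which a disoriented smoothing leaves a pair of cusps. They decorate the state
loops according to their cusps, obtain new gradings by counting decorations,
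and split the differential as $\partial'+\partial''$ accordingly. In our
setting, the cusps decide how the dots of Bar-Natan's theory act
on a loop, and this lets us compute top homology groups by hand. On those
groups, mutation changes the sign of exactly the terms that carry an odd
number of dots. It is therefore harmless whenever the parity of the number of
dots defines a new grading. We build a tangle for which it does not.
\bigbreak

The tangle is assembled from small pieces joined by heavily twisted bands.
That many twists on parallel strands imitate a tensor product over Khovanov's
arc algebra is an idea of Rozansky \cite{Ro}, developed by Willis \cite{Wi}.
We prove the case that we need. The modules of Section 4 resemble N\'emethi's
graded roots \cite{Ne}, and they are described by the token jumping moves on
independent sets studied in \cite{KMM}. Apart from the basic theory, the only
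outside input is the Khovanov homology of the torus link $T(3,3)$. The knots
are very large, and no computer calculation is involved.

\section{Khovanov homology for diagrams with ports}

Let $R=\Z[\frac12]$. We use the Frobenius algebra $V=R[t][x]/(x^2-t)$, with
$1\mapsto 1\otimes x+x\otimes 1$ under comultiplication, and the
corresponding category of dotted cobordisms \cite{BN,BN2,Kh3}. Setting $t=0$
gives Khovanov's theory over $R$. The complexes and homotopy equivalences
below are all defined over $\Z[t]$.

Write $[[D]]$ for the unnormalized complex of a diagram $D$. The homological
grading is called {\it height}, and {\it degree} means minus the quantum
grading. Thus a saddle has degree $1$, $x$ has degree $2$ and $t$ has degree
$4$. If $D$ has $n_+$ positive and $n_-$ negative crossings, then lowering
heights by $n_-$ and raising quantum gradings by $n_+-2n_-$ gives an isotopy
invariant up to homotopy. Overall shifts of a module are usually suppressed.
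The braid generator $\sigma_i$ has the identity as its $0$-smoothing and the
turnback $e_i$ as its $1$-smoothing.

A point $a$ of the diagram gives a chain map $x_a$, the {\it dot} at $a$. We
need two standard facts (for the first, see e.g.\ \cite{AD}).
\begin{enumerate}
\item[(F1)] If $a$ and $b$ lie on one strand, on opposite sides of a
crossing, then $x_a+x_b$ is null-homotopic.
\item[(F2)] A saddle followed by the reverse saddle is $x_a+x_b$, where $a$
and $b$ lie on the two arcs involved.
\end{enumerate}

A {\it port diagram} is an oriented link diagram on the sphere in which
finitely many discs, the {\it ports}, are left blank. Each port meets two
incoming and two outgoing ends, and can be filled by either of two
crossingless matchings. A {\it state} is a choice of matching at every port,
and $[[D]]$ is the direct sum over all states of the complexes of the filled
diagrams. The cobordisms between the two matchings form the arc algebra $\cA$
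of \cite{Kh2}. It is generated by the four dots and two saddles. We write $S$
for either saddle, or $S_i$ at the $i$-th port. Each port gives an action of
$\cA$ on $[[D]]$ by chain maps, and these actions commute.

A port is {\it alternating} if incoming and outgoing ends alternate around
it. Then both matchings respect the orientation, and we call them $0$ and
$1$. Otherwise the port is {\it parallel}. It then has an oriented matching
$\circ$ and a disoriented matching $\bullet$. As in \cite{DKM}, each arc of
$\bullet$ carries a {\it cusp}, where the orientation reverses.

Colour the regions of $D$ in checkerboard fashion, treating ports like
crossings. The {\it signed dot} $X_a$ is $x_a$ if the region to the left at
$a$ is black, and $-x_a$ otherwise. By (F1), the action of $X_a$ on homology
is unchanged when $a$ passes a crossing. It is also unchanged along an
oriented arc of a matching, and it changes sign at a cusp.
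\bigbreak

Each port diagram that we use comes with an integer $h\ge 0$ such that
$[[D]]$ has no homology above height $h$. Its {\it top module} $\Top(D)$ is
the homology at height $h$. Put
\[
\bTop(D)=\Top(D)\big/\textstyle\sum_{a,b}(X_a-X_b)\Top(D).
\]
On $\bTop(D)$ all signed dots act by one operator $X$. We set $H=2X$, so that
$\bTop(D)$ is a module over $R[H]$. Note that $H$ annihilates every state
containing a cusp.

At an alternating port the four ends have the same sign. After changing the
sign of one saddle if necessary, (F2) reads $SS=X_a+X_b$. We always make this
normalization. The port then makes $\bTop(D)$ a module over the
$R[H]$-algebra $\bA$ with two idempotents $0,1$, two saddles, and the
relations $SS=H$. Changing the signs of both saddles gives an isomorphic
module: multiply the part in state $1$ by $-1$.

At a parallel port the two arcs of $\circ$ have opposite signs, so (F2) reads
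$SS=\pm(X_a-X_b)$ there. The port makes $\bTop(D)$ a module over the
$R[H]$-algebra $\Lambda$ with two idempotents $\circ,\bullet$, two saddles,
and the relations
\[
SS=0,\qquad H=0\ \text{ in the state }\bullet .
\]
Reversing cobordisms identifies left and right modules over these algebras.

\section{Joining ports}

We first show that tensor products of top modules are again top modules. The
algebraic tool is right exactness. Suppose that $P$ is a bounded complex of
projective modules with no homology above height $0$, and that $Q$ is a
bounded complex with no homology above height $h$. Then $P\otimes Q$ has no
homology above height $h$, and its homology there is $H^0(P)\otimes H^h(Q)$.

\begin{lm}\label{join}
Let $D$ and $D'$ be port diagrams.
\begin{enumerate}
\item[(a)] $\bTop(D\sqcup D')=\bTop(D)\otimes_{R[H]}\bTop(D')$.
\item[(b)] Let $P,P'$ be two ports of $D$ of the same type. Fix a bijection
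between their matchings, taking $\circ$ to $\circ$ in the parallel case.
There is a port diagram, having the other ports of $D$ as its ports, whose
module $\bTop$ is the following. Take the part of $\bTop(D)$ in which the
matchings at $P$ and $P'$ correspond, and divide by the relations
\[
S_Pm=\pm S_{P'}m
\]
for all $m$ in states where they do not correspond. The sign depends only on
the matching of $m$ at $P$. For alternating ports, both signs are $+$ after
possibly changing the signs of both saddles at $P$.
\item[(c)] Suppose $D$ has one port, which is parallel. There is a diagram
$D''$ with the same port and no closed components such that
$\Top(D'')=\bTop(D)$. Its two arcs can be made to connect the ends in either
of the two ways allowed by the orientation. If $D$ has no ports, there is a
knot diagram $D''$ with $\Top(D'')=\bTop(D)$.
\end{enumerate}
\end{lm}

\begin{proof}
Part (a) follows from right exactness over $R[t]$.

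{\it Moving a port.} A port has four adjacent sectors. Pull it out through
one of them and over an arc, creating four crossings. For either matching,
two second Reidemeister moves undo this, with the same shift. Locally the new
tangle is a braid composed with the union of the matching and one strand.
Composition with a braid is an equivalence of homotopy categories, and the
morphisms of degree one between our two crossingless tangles are the integer
multiples of the saddle. So the Reidemeister equivalences carry each saddle
to plus or minus itself. They commute with all operations outside the disc
and hence, by (F1), with the signed dots. Thus $\Top(D)$ changes only by a
shift and by signs on the saddles of this port. At an alternating port the
two normalized saddles get the same sign, because $SS=X_a+X_b$ is preserved.

{\it The twisted band.} Seen from a sector, the four ends of a port are
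linearly ordered, and the matchings are $(14)(23)$ and $(12)(34)$. Passing to
an adjacent sector interchanges these descriptions. Move $P$ and $P'$ until
they face each other, through sectors chosen so that the given bijection
preserves the description. In the parallel case let $\circ$ be $(14)(23)$.
The directions of the four ends then read ${+}{-}{+}{-}$ or its reverse in
the alternating case, and ${+}{+}{-}{-}$ or its reverse in the parallel case.
Join the two ports by the braid $\Delta^N$, where $\Delta$ is the positive
half twist on four strands. The result is oriented for all $N$ of one parity.

We claim that $[[\Delta^N]]$, with heights lowered by $4N$, is homotopy
equivalent to a complex $C$ of crossingless tangles without loops, in which
every summand with through strands has height at most $3-N$. To prove this,
apply $\Delta$ to one summand at a time, lower heights by $4$, and form
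iterated cones. There are three cases.
\begin{itemize}
\item If the summand has no through strands, $\Delta$ is removed by an
isotopy. Four of its six crossings are negative, so the height is unchanged.
\item If it has two through strands, $\Delta$ is isotopic to one crossing on
those strands. Orient them in parallel; then three crossings of $\Delta$ are
negative. We obtain one summand with through strands, one height lower.
\item The identity gives the identity four heights lower, and summands with
fewer through strands at most two heights higher.
\end{itemize}
By induction the identity has height $-4N$, and summands with two through
strands have height at most $3-N$. This proves the claim.

Take $N$ much larger than the number of crossings of the diagram after the
ports have been moved. Then summands with through strands do not affect the
top homology, and we may truncate $C$ so as to omit them. What remains is a
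complex of projective $\cA$-bimodules. Its homology in heights $\ge0$ is that
of $\Delta^N$ closed off by matchings $y,y'$ at the two ends. Absorbing the
twists into $y'$ shows that this homology is concentrated in height $0$.
There it forms a bimodule $\cH$ that is free of rank one over the copy of
$\cA$ acting at $y$. Absorbing the twists into $y$ gives the same conclusion
on the other side. In both cases the generator is, up to signs, the sum of
the lowest degree generators of the two parts with $y=y'$.

So $\cH$ is $\cA$ twisted by a graded automorphism fixing the idempotents.
This automorphism takes each saddle to plus or minus itself. By (F1) it
identifies the signed dots at the two ends of each strand. By right exactness
the new top module is $\cH\otimes_{\cA\otimes\cA}\Top(D)$, and identifying all
signed dots gives (b). For alternating ports the two signs agree, again
because $SS=X_a+X_b$ is preserved.

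{\it Bands with two strands.} Given points $a,b$ of $D$, bring their arcs
face to face by second Reidemeister moves. Regard the two arcs as $e_1$, and
replace them by $\sigma_1^N$, where $N$ is large and has the parity required
by the orientations. The argument above applies, with the identity summand
now at height $-N$ and with $\cH=V$. It replaces $\Top(D)$ by its quotient by
$X_a-X_b$. Topologically we have added an oriented band. Use such bands to
merge every closed component into one of the two arcs, and then add one or
two bands between the two arcs. Each of the latter switches the way the ends
are connected and creates no closed component. Signed dots already agree
along each component of $D$, so now they all agree. This proves (c), the case
without ports being the same.
\end{proof}

When $P$ and $P'$ belong to different pieces of a disjoint union, (b) is the
tensor product over $\bA$ or over $\Lambda$. In the second case it may be
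twisted by signs on the saddles.

\section{Binomial modules}

Consider modules with $r$ alternating ports. For a state $s\in\{0,1\}^r$, let
$|s|$ be the number of ones. The {\it free module} on a generator $g$ of
state $s_g$ and degree $d_g$ has one copy of $R[H]$ in each state $s$. This
copy begins in degree $d_g+\mathrm{dist}(s,s_g)$, where dist is the Hamming
distance.

A {\it binomial module} is given by finitely many generators, with all the
numbers $d_g+|s_g|$ of the same parity, and finitely many homogeneous
relations $ag=a'g'$. Here each of $a,a'$ is $1$ or a saddle, and both sides
lie in the same state. In this section we realize every binomial module in
any given range of degrees.
\bigbreak

A {\it ladder} is a pair of concentric, oppositely oriented circles with some
ports placed between them. These ports are alternating. In state $0$ the two
circles pass through a port, and in state $1$ they turn back. If $j$ ports
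are in state $1$, there are $j$ loops for $j\ge1$ and two loops for $j=0$.

In each state, $\bTop$ of a ladder is $R[H]\nu$, where $\nu$ labels every
loop by $1$ and has degree minus the number of loops. A saddle takes $\nu$ to
$\pm\nu$ if it merges loops, and to $\pm H\nu$ if it splits a loop. Since
saddles at different ports commute and $SS=H$, the signs of the generators
can be chosen so that all these signs are $+$.

Let $\Gamma$ be a finite simple graph with $E$ edges and distinguished
vertices $\xi_1,\dots,\xi_r$. Take a ladder for every vertex, with one port
for each incident edge, and one extra port on the ladder of each $\xi_i$. For
every edge, join its two ports by Lemma \ref{join}, letting $0$ correspond to
$1$ and $1$ to $0$. The result $D_\Gamma$ has $r$ ports. Call two independent
sets of $\Gamma$ of the same size {\it equivalent} if one can pass from one
to the other through independent sets, exchanging one vertex at a time.

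\begin{lm}\label{graph}
In state $s$ and degree $-E-|s|-2k$, the module $\bTop(D_\Gamma)$ has a basis
indexed by the equivalence classes of independent $k$-sets of the graph
$\Gamma\setminus\{\xi_i: s_i=1\}$. For $k\le0$ there is a single basis
element, and in degrees of the other parity the module is zero. Saddles and
$H$ take the class of a set to the class of its subsets of the appropriate
size.
\end{lm}

\begin{proof}
Fix $s$. By Lemma \ref{join}, the module has one generator $\nu_o$ over
$R[H]$ for each orientation $o$ of $\Gamma$, the head of an edge being the end
whose port is in state $1$. Call a vertex {\it free} if none of its ports is
in state $1$. The free vertices form an independent set that avoids the
$\xi_i$ with $s_i=1$. If there are $f$ of them, $\nu_o$ has degree
$-E-|s|-2f$.

Suppose that $o$ and $o'$ differ at one edge. There are two intermediate
states, in which the ports of that edge are both $0$ or both $1$. Their
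degrees have the same sum as those of $\nu_o$ and $\nu_{o'}$, and each differs
from these by one. If $\nu_o$ and $\nu_{o'}$ have equal degree, the resulting
relations are $\nu_o=\nu_{o'}$ and its multiple by $H$. If $\nu_{o'}$ has the
larger degree, both relations say $\nu_{o'}=H\nu_o$. So a basis in our degree
is given by the components of the set of orientations with $f\ge k$, under
reversal of one edge at a time.

The orientations in which a given independent set is free form a nonempty
subcube, which is connected. Reversing an edge removes at most one free
vertex and adds at most one. Hence $k$-sets that are free in the same
component are equivalent. Conversely, let $Y\cup\{y\}$ and $Y\cup\{y'\}$ be
independent. Orient all edges at $Y\cup\{y,y'\}$ away from this set, except
for the edge $yy'$ if there is one. The two sets are then free either in the
same orientation or in two orientations that differ at $yy'$. The last
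assertion holds because saddles and $H$ do not change $o$.
\end{proof}

\begin{thm}\label{binom}
For every binomial module $B$ and every integer $d$ there is a graph $\Gamma$
such that $\bTop(D_\Gamma)$, suitably shifted, agrees with $B$ in all degrees
$\le d$.
\end{thm}

\begin{proof}
Form a graph $\Theta$ with a vertex for each generator and a long path from
$g$ to $g'$ for each relation $ag=a'g'$. Divide the path into three long
{\it stretches}. Label their vertices $\theta$ by the state and degree
$(s_\theta,d_\theta)$ of $g$, of the relation, and of $g'$, respectively. In
state $s$ and degree $d'$ (of the right parity), a basis of $B$ is given by
the components of the subgraph $\Theta(s,d')$ spanned by the vertices with
$d_\theta+\mathrm{dist}(s,s_\theta)\le d'$.

Choose a large integer $c$ of the right parity. We attach to each $\theta$ a
set
\[
Y_\theta=\{\xi_i:(s_\theta)_i=0\}\cup P_\theta,\qquad
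|P_\theta|=\tfrac12(c+|s_\theta|-d_\theta).
\]
The elements of the sets $P_\theta$ are called {\it private}. The sets $P_g$
of the generators are pairwise disjoint. Along a path we treat $P_\theta$ as
a queue. Within a stretch, each step removes the oldest element and adds one.
At a step between stretches the required size changes by at most one, and we
remove the oldest element, add one, or do nothing, accordingly. The elements
added last are those of $P_{g'}$, and all other added elements are new. Thus
neighbouring sets $Y_\theta$ differ by at most one removal and one addition.

Make each stretch more than twenty times as long as the largest $P_\theta$.
The {\it support} of an element is the set of $\theta$ such that $Y_\theta$
contains it. The support of a private element is a subtree of $\Theta$, short
compared with a stretch.

Let $\Gamma$ have the $\xi_i$ and the private elements as vertices. Join two
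of them by an edge unless they lie in a common $Y_\theta$ or are both among
the $\xi_i$. We claim that an independent set containing a private element
lies in some $Y_\theta$. The supports of its private elements meet pairwise,
so their union is a subtree $\Theta'$ containing at most one step between
stretches. Each $\xi_i$ in the set has support meeting $\Theta'$. That
support contains all of $\Theta'$, except that for at most one $i$ it may
contain only one side of that step. We therefore have pairwise intersecting
subtrees of a tree, and they have a common vertex. This proves the claim.

Fix $s$, and delete the $\xi_i$ with $s_i=1$. If $k_\theta$ is the remaining
size of $Y_\theta$, then
\[
-|s|-2k_\theta=d_\theta+\mathrm{dist}(s,s_\theta)-c-2r .
\]
So, for $d'=c+2r-|s|-2k$, the vertex $\theta$ lies in $\Theta(s,d')$ exactly
when $k_\theta\ge k$. As $c$ is large, $k>r+1$ whenever $d'\le d$.

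By the claim, every independent $k$-set lies in some $Y_\theta$. All
$k$-subsets of one $Y_\theta$ are equivalent, and neighbouring vertices of
$\Theta(s,d')$ give equivalent $k$-sets. Conversely, suppose $k$-subsets of
$Y_\theta$ and $Y_{\theta'}$ differ by at most one exchange. They share a
private element. So $\theta$ and $\theta'$ are joined by a short path, every
vertex of which has the label of $\theta$ or of $\theta'$, and this path lies
in $\Theta(s,d')$. Thus the basis of Lemma \ref{graph} is in bijection with
the basis of $B$. On both sides, saddles and $H$ take the class of $\theta$ to
the class of $\theta$, so we have an isomorphism of modules in degrees
$\le d$.
\end{proof}

\section{A relation with three terms}

Binomial relations cannot produce odd torsion. For that we need one more
piece. Let $\delta=\sigma_1\sigma_2$ on three strands, and let $P$ denote a
port on the first two strands, to be filled by the identity or by $e_1$. Let
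$D_\triangle$ be the closure of $(P\delta)^3$.

When all three ports are filled by the identity we get the torus link
$T(3,3)$, with one port between each pair of components. Orient one component
against the direction of the braid. Two ports are then alternating. We call
them $1$ and $2$, with the identity as state $0$. The third port is parallel,
with the identity as $\circ$, and we write $S$ for its saddles. Put
$W=\bTop(D_\triangle)$, taken at height $4$.

\begin{lm}\label{three}
The complex $[[D_\triangle]]$ has no homology above height $4$. After a shift
of degree, the following hold.
\begin{enumerate}
\item $W(10\circ)$, $W(01\circ)$ and $W(11\circ)$ are free of rank one over
$R[H]$. They are generated by $w_1$ and $w_2$, of degree $0$, and by
$\tau=S_2w_1=S_1w_2$.
\item $W(00\bullet)$, $W(10\bullet)$ and $W(01\bullet)$ are free of rank one
over $R$. They are generated by $w_3$, of degree $0$, by $Sw_1=S_1w_3$, and by
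$Sw_2$. Also $W(11\bullet)=0$.
\item $W(00\circ)$ lies in odd positive degrees. In degree $1$ it has the
basis $z_1=S_1w_1$, $z_2=S_2w_2$, and
\[
Sw_3=\pm(z_1-z_2),\qquad S_1z_1=S_1z_2=Hw_1 .
\]
\end{enumerate}
\end{lm}

\begin{proof}
We first work in $\Top(D_\triangle)$. The unoriented diagram has a cyclic
symmetry, so only the number of turnbacks matters. Recall that $\delta^3$ is
the full twist, and that $\delta e_1$ and $e_2\delta$ are related by second
Reidemeister moves.

With one turnback we have the closure of $e_1\delta^3$, an unlink of two
components. With two we have the closure of $e_1e_2\delta^3$, an unknot. In
both cases $n_-=4$ and $n_+=2$. So the homology is $V\otimes V$ or $V$, at
height $4$, with generator in unnormalized quantum grading $8$ or $7$. With
three turnbacks we have an unknot with three negative and three positive
curls, whose homology is at height $3$.

The Khovanov homology of $T(3,3)$ over $R$ is free, with Poincar\'e polynomial
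\[
q^3+q^5+u^2q^7+u^3q^{11}+u^4(q^9+3q^{11}+2q^{13}),
\]
where $u$ records height \cite{Tu,CLSS}. By the graded Nakayama lemma, the
homology over $R[t]$ also vanishes above height $4$. At height $4$ its part
of lowest degree is $R^2$, in unnormalized quantum grading $7$. Shift degrees
so that the generators $w_1,w_2,w_3$ of the three unlinks have degree $0$.
Then the unknots and this copy of $R^2$ begin in degree $1$.

Consider the unlink of $w_i$, and a port $j\neq i$. The two arcs of that port
lie on different components. By (F2), applying its saddle twice to $w_i$
gives a sum or difference of the dots on the two components, which is not
divisible by any non-unit of $R$. So applying the saddle once gives a
generator of the homology of the unknot. After rescaling $w_2$ and $w_3$ by
units we have $S_2w_1=S_1w_2$ and $Sw_1=S_1w_3$. This gives (1) and (2), since
$H$ is zero in the presence of a cusp.

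Let $X'$ and $X''$ be the signed dots on the two components of the unlink of
$w_1$, the first being the component through port $1$. Then
\begin{align*}
S_1z_1&=2X'w_1,\\
S_1z_2&=S_2S_2w_1=(X'+X'')w_1,\\
S_1Sw_3&=SSw_1=\pm(X'-X'')w_1 .
\end{align*}
The first two elements are a basis of the degree $2$ part of $V\otimes V$.
Hence $S_1$ maps our copy of $R^2$ onto that part, and so isomorphically.
Therefore $z_1,z_2$ is a basis and $Sw_3=\pm(z_1-z_2)$. Identifying the signed
dots does not affect the lowest degree, and (3) follows.
\end{proof}

\section{Dotted gradings and mutation}

\subsection{General setup}

A diagram with one parallel port is a tangle with four ends. Let $T$ and $T'$
be two such tangles for which $\Top=\bTop$, with top modules $M$ and $N$. Glue
them along their ports so that $\circ$ corresponds to $\circ$. There are two
ways to do this. They differ by the rotation of $T$ through $\pi$ in the
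plane, which is a mutation.

The complex of the union is $[[T]]\otimes_{\cA}[[T']]$, and both factors are
complexes of projective modules \cite{Kh2}. So the top homology of the union
is $M\otimes_{\cA}N$. The rotation preserves both matchings and both saddles,
and it takes each end to the opposite end. Opposite ends of a parallel port
have opposite signs. Hence the top homology groups of the two unions are
\begin{equation}\label{two}
M\otimes_\Lambda N\qquad\text{and}\qquad M^\mu\otimes_\Lambda N ,
\end{equation}
where $M^\mu$ is $M$ with $H$ replaced by $-H$ and the saddles unchanged.

Call a $\Z/2$-grading of $M$ {\it dotted} if the saddles preserve it and $H$
changes it. Given such a grading, multiplying the odd part by $-1$ is an
isomorphism $M\cong M^\mu$. Since $M^\mu\otimes N=M\otimes N^\mu$, the two
groups in (\ref{two}) are isomorphic if either factor has a dotted grading.

We shall realize the following module $M_p$, where $\lambda=\pm1$:
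\begin{equation}\label{Mp}
M_p=Rg\oplus Rg'\oplus(\Z/p^2)\,y,\qquad
Sg=pg',\quad Sg'=\lambda py,\quad Hg=py .
\end{equation}
Here $g,g',y$ have states $\circ,\bullet,\circ$ and degrees $0,1,2$. It has no
dotted grading: the first two relations force $g$, $g'$ and $y$ to have the
same parity, and the third forbids this. After tensoring with a field the
obstruction disappears.

\subsection{The construction}

\begin{thm}\label{main}
For every odd prime $p$ there are mutant knots $K,K'$, integers $i,j$ and a
finitely generated $R$-module $U$ such that
\[
\Kh^{i,j}(K;R)\cong U\oplus\Z/p^2\oplus(\Z/p)^2,\qquad
\Kh^{i,j}(K';R)\cong U\oplus(\Z/p)^3 .
\]
In particular $\Kh^{i,j}(K;\Z)\not\cong\Kh^{i,j}(K';\Z)$.
\end{thm}

The proof has two parts. We first build a tangle whose top module contains
$M_p$ as a summand in degrees $\le2$, and then glue two such tangles.
\bigbreak

{\bf Part 1. The tangle.}

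Join two copies of $D_\triangle$ along their parallel ports. The result has
four alternating ports. Number them $3,4$ on the first copy and $5,6$ on the
second. Its module $F=W\otimes_\Lambda W$ vanishes in negative degrees. We
write its states as $(s_3s_4;s_5s_6)$.

By Lemma \ref{three}, the part $W(10\circ)\oplus W(10\bullet)$ is the free
$\Lambda$-module on $w_1$. Hence
\[
F(s_3s_4;10)=W(s_3s_4\circ),
\]
and we use the names $w_1,w_2,\tau,z_1,z_2$ for the corresponding elements of
$F$. In degrees $\le1$, the part $F(00;00)$ is spanned by $w_3\otimes w_3$,
and
\[
S_5(w_3\otimes w_3)=w_3\otimes Sw_1=\pm Sw_3\otimes w_1=\pm(z_1-z_2).
\]

Let $B$ be the binomial module with six ports and the following generators.
\[
\begin{array}{c|c|c}
\text{generators}&\text{state }(s_1s_2;s_3s_4;s_5s_6)&\text{degree}\\ \hline
b_0,\ b_p&(10;11;10)&-1\\
v_0,\dots,v_{p+1}&(00;11;10)&0\\
\gamma&(11;11;10)&0\\
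\beta_1,\dots,\beta_{p+1}&(00;00;10)&0
\end{array}
\]
Its relations are
\begin{gather}
S_3\beta_k=S_4v_k,\qquad S_4\beta_k=S_3v_{k-1},\qquad
S_5\beta_k=S_5\beta_{k+1},\label{inner}\\
S_1b_0=v_0,\qquad S_1b_p=v_p,\qquad S_2\gamma=S_1v_1,\qquad
S_1\gamma=S_2v_{p+1},\label{outer}
\end{gather}
for all $k$ for which the terms are defined. By Theorem \ref{binom}, some
$D_\Gamma$ realizes $B$ in degrees $\le2$. Since $F$ and $W$ vanish in
negative degrees, the higher degrees of $B$ will not affect the degrees
$\le2$ of anything below.

Join ports $3,4,5,6$ of $D_\Gamma$ to those of $F$, and call the resulting
module $G$. To present it, we tensor the presentation of $B$ with $F$. Each of
$b_k$, $v_k$ and $\gamma$ is tensored with $F(11;10)=R[H]\tau$. It therefore
gives one generator of $G$, one degree higher, which we denote by the same
letter. In degrees $\le2$, each $\beta_k$ gives two generators $z_1\beta_k$
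and $z_2\beta_k$, of degree $1$. Tensoring the relations (\ref{inner}) with
$w_1$, $w_2$ and $w_3\otimes w_3$ respectively gives
\[
z_1\beta_k=v_k,\qquad z_2\beta_k=v_{k-1},\qquad
(z_1-z_2)\beta_k=(z_1-z_2)\beta_{k+1}.
\]
Tensoring them with other elements of $F$ gives relations of degree at least
$3$. The effect is to eliminate the $\beta_k$ and to impose
\[
v_k=v_0+k\zeta,\qquad\text{where }\zeta=v_1-v_0 .
\]
So in degrees $\le2$, the module $G$ has the following presentation. The
generators are $b_0,b_p$ in state $10$ and degree $0$, the elements
$v_0,\zeta$ in state $00$ and degree $1$, and $\gamma$ in state $11$ and degree
$1$. The relations are (\ref{outer}).

Now join the two ports of $G$ to ports $1$ and $2$ of a third copy of
$D_\triangle$. One parallel port remains. Let $M$ be the resulting
$\Lambda$-module, and tensor the presentation of $G$ with $W$. The module $M$
vanishes in negative degrees. In degrees $\le2$ it is spanned over $R$ by the
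following elements, where $k\in\{0,p\}$ and $v\in\{v_0,\zeta\}$:
\[
\begin{array}{ll}
\text{degree }0:& w_1b_k,\\
\text{degree }1:& Sw_1b_k,\quad w_3v,\\
\text{degree }2:& Hw_1b_k,\quad z_1v,\quad z_2v,\quad \tau\gamma .
\end{array}
\]
Tensor the relation $S_1b_k=v_k$ with $w_3$, $z_1$ and $z_2$, and the last
two relations of (\ref{outer}) with $w_1$ and $w_2$ respectively. By Lemma
\ref{three} we obtain
\[
Sw_1b_k=w_3v_k,\qquad Hw_1b_k=z_1v_k=z_2v_k,\qquad
\tau\gamma=z_1v_1=z_2v_{p+1}.
\]
These are all the relations in degrees $\le2$. Put
\[
e=w_1b_0,\qquad g=w_1(b_p-b_0),\qquad g'=w_3\zeta,\qquad y=z_2\zeta .
\]
Degree $0$ has the basis $e,g$. Degree $1$ has the basis $Se=w_3v_0$ and $g'$,
and $Sg=pg'$. In degree $2$ the relations reduce to
\[
He=z_1v_0=z_2v_0,\qquad Hg=p\,z_1\zeta=py,\qquad z_1\zeta=(p+1)y .
\]
So this degree is $R\,He\oplus(\Z/p^2)y$. Finally,
\[
Sg'=\pm(z_1-z_2)\zeta=\pm py .
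\]
We conclude that, modulo degrees above $2$,
\begin{equation}\label{split}
M=M'\oplus M_p ,
\end{equation}
where $M'$ has the basis $e,Se,He$. The module $M'$ has a dotted grading, in
which $e$ and $Se$ are even and $He$ is odd.
\bigbreak

{\bf Part 2. The two knots.}

Apply Lemma \ref{join}(c) to the diagram of Part 1. We obtain tangles $T$ and
$T'$ without closed components, both with top module $M$. We arrange that the
arcs of $T$ join opposite ends, and that the arcs of $T'$ join the ends as
$\circ$ does. Then both ways of gluing $T$ to $T'$ give knots, and these
knots are mutants.

The rotation reverses both arcs of $T$. So the two diagrams have the same
numbers of positive and negative crossings, and their complexes have the same
normalization. By (\ref{two}), their top homology groups are
$M\otimes_\Lambda M$ and $M^\mu\otimes_\Lambda M$. By right exactness, the
Khovanov homology groups at this height are the quotients by $t$. Both modules
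begin in degree $0$ and $t$ has degree $4$, so taking the quotient does not
change degree $2$. Let $(i,j)$ be the corresponding bidegree.

Expand both tensor products in degree $2$ using (\ref{split}). The three
summands that involve $M'$ are the same for the two knots, because $M'$ has a
dotted grading. Call their sum $U$. The remaining summand is the degree $2$
part of $M_p\otimes_\Lambda M_p$ for one knot, $K$, and of
$M_p^\mu\otimes_\Lambda M_p$ for the other, $K'$. It is generated by
\[
\alpha=y\otimes g,\qquad \alpha'=g\otimes y,\qquad \omega=g'\otimes g',
\]
with $p^2\alpha=p^2\alpha'=0$. By (\ref{Mp}), moving a saddle across the
tensor sign gives the relations
\[
\lambda p\,\alpha=p\,\omega=\lambda p\,\alpha' .
\]
Moving $H$ across gives $p\alpha=p\alpha'$ for $K$, and $p\alpha=-p\alpha'$
for $K'$.

For $K$ the last relation is redundant. The group is then the direct sum of
the cyclic groups generated by $\omega$, $\alpha-\lambda\omega$ and
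$\alpha'-\lambda\omega$, of orders $p^2$, $p$ and $p$. For $K'$ the last
relation gives $2p\alpha=0$. Hence $p\alpha=p\alpha'=p\omega=0$, and the group
is $(\Z/p)^3$. The resulting groups $\Kh^{i,j}(\,\cdot\,;R)$ have torsion
subgroups of different orders. They are localizations of the integral groups,
so those differ too. This completes the proof of Theorem \ref{main}. \qed

\section{Applications}

The same construction gives information about the Lee spectral sequence
\cite{Lee}, whose differentials have bidegrees $(1,4l)$ for $l\ge1$. Manolescu
and Marengon \cite{MM} disproved the Knight Move Conjecture by finding a knot
for which a differential with $l\ge2$ is non-zero. In fact every $l$ occurs.

\begin{thm}
For every $l\ge1$ there is a knot whose Lee spectral sequence, over every
field of characteristic different from $2$, has a non-zero differential of
bidegree $(1,4l)$.
\end{thm}

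\begin{proof}
Let $\Gamma$ be the complete bipartite graph with $2l+1$ vertices in each
part, and take $r=0$. Its independent $k$-sets form two equivalence classes
for $2\le k\le 2l+1$, and one class for $k=1$. By Lemma \ref{graph},
\[
\bTop(D_\Gamma)\cong R[H]\oplus R[H]/(H^{2l}).
\]
By Lemma \ref{join}(c) this is the top homology of a knot. Let $\mathbb F$ be
a field of characteristic different from $2$. Since $H^2=4t$, right exactness
shows that the homology over $\mathbb F[t]$ has a summand
$\mathbb F[t]/(t^l)$. A bounded complex of finitely generated free graded
$\mathbb F[t]$-modules is a direct sum of copies of $\mathbb F[t]$ and of
two-term complexes given by multiplication by powers of $t$. So there is a
summand given by $t^l$, and it yields the required differential.
\end{proof}

These knots have $X$-torsion of order $2l$. Hence the lower bound for the
unknotting number given by Alishahi and Dowlin \cite{AD} takes arbitrarily
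large values.

\section{Open questions}

Our knots contain many long twist regions, and we have made no attempt to
keep them small. It would be interesting to find a pair within reach of a
computer. The module $M_p$ suggests looking at tangles in which odd torsion
occurs together with $H$-torsion of order at least two.
\bigbreak

The argument uses both the action of $H$ and the ring $\Z/p^2$. It therefore
says nothing about reduced homology, where the dot at the base point acts as
zero, or about coefficients in a field. Can the reduced integral homology of
mutant knots differ? Can the $2$-primary torsion of their unreduced homology
differ? For the second question one would need a source of top modules that
works without inverting $2$.

\end{document}
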